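\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dlog}{d\log}

\title[Algebraically primitive curves with simple zeros]{Algebraically Primitive Teichm\"uller Curves with Simple Zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the principal stratum of Abelian differentials contains no algebraically primitive Teichm\"uller curve when $g\ge7$. Hence the principal strata of all genera together contain only finitely many such curves. More generally, the genus of an algebraically primitive Teichm\"uller curve in $\cH(k_1,\ldots,k_n)$ is at most $6+C\sum_i(k_i-1)$ for an absolute constant $C$.
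\end{abstract}

\maketitle

\section{Introduction}
Let $\cH(k_1,\ldots,k_n)$ be the stratum of pairs $(X,\omega)$ in which $X$ is a compact Riemann surface of genus $g\ge2$ and $\omega$ is a holomorphic one form with zeros of orders $k_1,\ldots,k_n$. Its codimension in the Hodge bundle is $\sum_i(k_i-1)$. The open stratum $\cH(1^{2g-2})$ is called \emph{principal}.

If the $\mathrm{GL}^+(2,\mathbb R)$ orbit of $(X,\omega)$ is closed, it projects to a \emph{Teichm\"uller curve} in moduli space. The traces of the stabilizer of $(X,\omega)$ in $\mathrm{SL}(2,\mathbb R)$ generate the \emph{trace field} $K$, which has degree at most $g$. The curve is \emph{nonarithmetic} if $K\ne\bQ$, and \emph{algebraically primitive} if $[K:\bQ]=g$.

Yang \cite{Yang} bounded the rank of an orbit closure by its rel plus $1+\sum_i(k_i-1)$. Using \cite{EFW18}, Yang deduced that each principal stratum contains only finitely many nonarithmetic Teichm\"uller curves. This does not say what the curves are, or how their number depends on $g$. In genus two, McMullen showed that the only one is generated by the regular decagon \cite{McM06}. Our first result settles the algebraically primitive case in all but four of the other genera.

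\begin{theorem}\label{thm:main}
For $g\ge7$, the principal stratum of genus $g$ contains no algebraically primitive Teichm\"uller curve.
\end{theorem}

\begin{corollary}\label{cor:finite}
The union of the principal strata of all genera contains only finitely many algebraically primitive Teichm\"uller curves.
\end{corollary}

The proof is local on the stable curve at a cusp, so it tolerates a positive proportion of multiple zeros. This gives an inequality in every stratum, with the same correction term as in Yang's inequality.

\begin{theorem}\label{thm:general}
If a stratum $\cH(k_1,\ldots,k_n)$ of genus $g$ contains an algebraically primitive Teichm\"uller curve, then
\[
g\le 6+10^8\sum_{i=1}^n(k_i-1).
\]
\end{theorem}

\begin{corollary}\label{cor:codim}
For every $c$, the strata of genus at least three and codimension at most $c$ in the Hodge bundle together contain only finitely many algebraically primitive Teichm\"uller curves.
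\end{corollary}

We have not tried to optimize the constant. We do not decide the existence question in the principal strata of genus $3\le g\le6$, and our results do not apply to curves whose trace field has degree less than $g$.

Genus two contains infinitely many algebraically primitive Teichm\"uller curves \cite{Cal04,McM03}. In higher genus, finiteness was proved for the hyperelliptic components of $\cH(g-1,g-1)$ by M\"oller \cite{Mol08}, for minimal strata in odd prime genus by Matheus and Wright \cite{MW15}, and for genus three by Bainbridge, Habegger and M\"oller \cite{BHM16}. Eskin, Filip and Wright then proved it in each genus $g\ge3$ \cite{EFW18}. These theorems treat one genus at a time. The closest results that are uniform in the genus are those of Lee \cite{Lee26a,Lee26b}, who classified the algebraically primitive curves in the hyperelliptic components of $\cH(g-1,g-1)$ for $g\ge3$ and of $\cH(2g-2)$ for $g\ge5$.

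Our starting point is M\"oller's theorem that differences of zeros are torsion in the Jacobian \cite{Mol06}. At a cusp it forces certain cross ratios to be roots of unity, and this is the form in which it is used in \cite{McM06,Mol08,BHM16}. We also use the next term of its expansion in the plumbing parameter. Expansions of this kind are well known (see \cite{HN20}), and the idea of differentiating a relation among relative periods comes from \cite{Yang}. The two terms together restrict the dual graph of the stable curve so strongly that it has at most eight vertices. No enumeration of relations among roots of unity is needed.

\section{Proof of Theorem~\ref{thm:main}}
Let $(X,\omega)\in\cH(k_1,\ldots,k_n)$ generate an algebraically primitive Teichm\"uller curve of genus $g\ge3$. The stratum is arbitrary until the end of this section. We use three known facts.
\begin{enumerate}
\item In the direction of any saddle connection, $X$ decomposes into cylinders with commensurable moduli \cite{Vee89}.
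\item The period map identifies $H_1(X;\bQ)$ with a two-dimensional $K$-subspace of $\bC$, on which the affine group acts $K$-linearly \cite{KS00,McM03}.
\item After a finite base change, the difference of any two zeros is a torsion section of the family of Jacobians over the Teichm\"uller curve \cite{Mol06}.
\end{enumerate}

Rotate $\omega$ so that the horizontal direction is periodic. Making all horizontal cylinders infinitely tall gives a stable curve $X_0$ with dual graph $\Gamma$. An affine multitwist $T$ in these cylinders acts on $H_1(X;\bQ)\cong K^2$, so $T-1$ has rank $g$ over $\bQ$. The core curves therefore span a space of dimension $g$, and every component $X_v$ of the normalization of $X_0$ is a copy of $\mathbb P^1$. We write $\zeta$ for a coordinate on it.

An \emph{end} is a preimage $p$ of a node, and $p'$ denotes the other preimage of the same node. The limit $\omega_0$ of $2\pi i\,\omega$ has a simple pole at each end $p$. Its residue $c_p=-c_{p'}$ is, up to sign, the circumference of the corresponding cylinder. Since $c_p\neq0$, the graph $\Gamma$ has no bridges. Each vertex carries at least one zero, and its degree is $2$ plus the sum of the orders of its zeros. We call a vertex \emph{simple} if all its zeros are simple.

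Choose $\mu>0$ so that $\mu$ times the modulus of each cylinder $e$ is an integer $n_e$, and put $n_p=n_e$ for the two ends of $e$. Apply the matrices $\left(\begin{smallmatrix}1&\operatorname{Re}\tau\\0&\operatorname{Im}\tau\end{smallmatrix}\right)$ to $(X,\omega)$ and set $t=e^{2\pi i\tau/\mu}$. The resulting surfaces form a family $\cX$ over a disc, obtained from $X_0$ by the plumbing
\[
\xi_p\xi_{p'}=t^{n_p}.
\]
Here $\xi_p$ is a local coordinate at $p$ in which $\omega_0=c_p\,d\xi_p/\xi_p$. Away from the nodes the family is a product, and the zeros are constant sections. If a form $\eta$ has at most a simple pole at $p$, define $\eta[p]$ by
\[
\eta=\bigl(\Res_p\eta\cdot\xi_p^{-1}+\eta[p]+O(\xi_p)\bigr)\,d\xi_p .
\]
In particular $\omega_0[p]=0$.

A \emph{cycle} is a simple closed path $\gamma$ in $\Gamma$. It determines a stable differential $\alpha_\gamma$, which is $\dlog\frac{\zeta-p}{\zeta-q}$ on a vertex that $\gamma$ enters at $p$ and leaves at $q$, and is zero on all other vertices. By (2), a rational relation among circumferences already holds in homology. Intersecting it with $\gamma$ gives
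\begin{equation}\label{eq:rational}
\sum_p\lambda_pc_p=0\ \text{ with }\lambda_p\in\bQ
\quad\Longrightarrow\quad
\sum_p\lambda_p\Res_p\alpha_\gamma=0\ \text{ for every cycle }\gamma .
\end{equation}
Thus $c_p/c_q$ is irrational if some cycle contains the edge of $p$ but not the edge of $q$.

Two ends at $v$ belong to the same \emph{branch} if some cycle passes through $v$ along them. A branch is either a loop or the set of ends leading to one component of $\Gamma\setminus v$. It contains at least two ends, and its residues sum to zero.

A \emph{torsion differential} is a collection $\theta=(\theta_v)$ of forms on the $X_v$ with the following properties. Its poles are simple and lie at ends or at zeros of $\omega_0$. Its residues are rational. Finally, there is a rational valued \emph{potential} $\varphi$ on the vertices such that
\[
\Res_p\theta=\frac{\varphi(w)-\varphi(v)}{n_p}\qquad\text{whenever }p\in X_v,\ p'\in X_w .
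\]
We write $\supp\theta$ for the set of vertices with $\theta_v\ne0$.

Given $\theta$, let $D=\sum_z(\Res_z\theta)\,z$, summed over the zeros. By (3), there are $N\ge1$ and a meromorphic function $f$ on $\cX$ whose divisor is $ND$ plus a divisor supported on $X_0$, after shrinking the disc. Let $b_v$ be the order of $f$ along $X_v$, and put $f_v=(t^{-b_v}f)|_{X_v}$.

Consider a node with ends $p\in X_v$ and $p'\in X_w$, and let $j$ be the order of $f_v$ at $p$. Comparing the means of $\log|f|$ over the two boundary circles of the plumbing annulus gives $b_w=b_v+jn_p$. Since $\cX$ is normal, $f/(t^{b_v}\xi_p^j)$ is a unit near the node, so
\begin{equation}\label{eq:node}
f=t^{b_v}\xi_p^{\,j}\exp\Bigl(C(t)+\sum_{i\ge1}A_i(t)\xi_p^i+\sum_{i\ge1}B_i(t)\xi_{p'}^i\Bigr)
\end{equation}
with holomorphic coefficients. The residue theorem on each component shows that $b-N\varphi$ is harmonic on $\Gamma$ for the edge lengths $n_e$, hence constant. Therefore $\dlog f_v=N\theta_v$.

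\begin{lemma}\label{lem:zero}
Let $\theta$ be a torsion differential. Suppose that a cycle $\gamma$ meets $\supp\theta$ in a single vertex $w$, through the ends $p$ and $q$. Then $\exp\int_p^q\theta_w$ is a root of unity.
\end{lemma}

\begin{proof}
We have $j=0$ at every node of $\gamma$, so by \eqref{eq:node} the functions $f_v$ take equal nonzero values on the two sides of these nodes. They are constant on the vertices of $\gamma$ other than $w$. Hence $f_w(p)=f_w(q)$.
\end{proof}

\begin{lemma}\label{lem:one}
Let $\theta$ be a torsion differential, let $U$ be a set of vertices, and let $\alpha$ be a stable differential vanishing outside $U$. Let $\nu\ge1$ be an integer. Suppose that $n_e\ge\nu$ for every edge $e$ that meets $U$ and either leaves $U$ or meets $\supp\theta$. Then
\[
\sum_p\alpha[p]\,\theta[p']=0,
\]
where the sum is over the ends $p$ on vertices of $U$ with $n_p=\nu$.
\end{lemma}

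\begin{proof}
Away from the ends, write
\[
f=t^{b_v}f_v\exp\Bigl(\sum_{k\ge1}t^k\Phi_{v,k}\Bigr),
\]
with $\Phi_{v,k}$ holomorphic on the complement of the ends in $X_v$. Substituting $\xi_{p'}=t^{n_p}/\xi_p$ in \eqref{eq:node} shows two things. First, the Laurent series of $\Phi_{v,k}$ at $p$ and of $\Phi_{w,k}$ at $p'$ have the same constant term. Second, the coefficient of $\xi_p^{-i}$ in $\Phi_{v,k}$ is the coefficient of $t^{k-in_p}$ in $B_i$. We also have $B_1(0)=N\theta[p']$, and all $B_i(0)$ vanish if $\theta_w=0$. For $l\ge1$, the coefficient of $t^l$ in $B_i$ is the coefficient of $\xi_{p'}^i$ in $\Phi_{w,l}$.

Let $1\le k\le\nu$, and suppose that $\Phi_{u,l}$ is constant for all $u\in U$ and $l<k$. Let $p$ be an end on $v\in U$. If $n_p<\nu$, then $w\in U$ and $\theta_w=0$, so $\Phi_{v,k}$ has no pole at $p$. If $n_p\ge\nu$, there can be a pole only when $k=n_p=\nu$, and the polar part is then $N\theta[p']/\xi_p$. By induction, $\Phi_{v,k}$ is constant for $k<\nu$, and we have found all the poles of $\Phi_{v,\nu}$.

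Now sum the residues of $\Phi_{v,\nu}\,\alpha$ over all $v\in U$. The contributions of the constant terms cancel in pairs, because $\alpha$ has opposite residues at $p$ and $p'$ and has no residue on edges leaving $U$. What remains is $N$ times the sum in the statement.
\end{proof}

Let $Q_v$ be the set of ends at $v$ for which $n_p$ is smallest. Let $\Theta_v$ be the space of forms on $X_v$ whose only poles are simple poles at zeros of $\omega_0$. It is spanned by torsion differentials supported on $v$. Taking $U$ to be the set of all vertices, we obtain
\begin{equation}\label{eq:key}
\sum_{p\in Q_v}\theta[p]\,\alpha[p']=0\qquad\text{for all }\theta\in\Theta_v\text{ and all stable differentials }\alpha .
\end{equation}

The next lemma uses only the classical cross ratio condition (compare \cite{BHM16}).

\begin{lemma}\label{lem:circle}
If $v$ carries at least three zeros, then every branch at $v$ has exactly two ends. In a suitable coordinate the zeros lie on $\mathbb R\cup\{\infty\}$ and the two ends of each branch are complex conjugate.
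\end{lemma}

\begin{proof}
Let $p,q$ be in the same branch. Lemma~\ref{lem:zero}, applied to $\dlog\frac{\zeta-z}{\zeta-z'}$, shows that $|z-p|/|z-q|$ is the same for all zeros $z$. So the zeros lie on a circle, and reflection in it exchanges $p$ and $q$. Three zeros determine the circle, so $p$ determines $q$.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $\{p,q\}$ be a branch at $v$ that leads to a component $\beta$ of $\Gamma\setminus v$. Then some cycle $\gamma\subset\beta$ passes through the vertex carrying $p'$, and $\alpha_\gamma[p']\ne0$.
\end{lemma}

\begin{proof}
Let $w$ carry $p'$. If no cycle of $\beta$ passes through $w$, every edge of $\beta$ at $w$ is a bridge of $\beta$. Since $\Gamma$ has no bridges, each of these edges separates $w$ from the vertex carrying $q'$. There is at most one such edge, and there is none if $q'\in X_w$. So $w$ has degree at most two, which is impossible. Finally, $\alpha_\gamma$ has two simple poles and no zeros on $X_w$.
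\end{proof}

\begin{proposition}\label{prop:twozeros}
A simple vertex $v$ carries at most two zeros. If it has two branches, then $Q_v$ contains no end of a loop.
\end{proposition}

\begin{proof}
Let $v$ carry $m$ zeros. If $m\ge3$, or if $v$ has two branches, then there are $m/2+1$ branches $\{p_j,q_j\}$, each with two ends. Put $\omega_j=\dlog\frac{\zeta-p_j}{\zeta-q_j}$ and $c_j=c_{p_j}$, so that $\omega_0=\sum_jc_j\omega_j$ on $X_v$. For $i\ne j$, the form
\[
\theta_{ij}=\omega_i\omega_j/\omega_0
\]
belongs to $\Theta_v$, because the zeros are simple. It vanishes at the ends of the branches other than $i$ and $j$. At each end $p$ of the branch $j$ we have $\theta_{ij}[p]=\omega_i[p]/c_j\ne0$.

Suppose that $m=2$ and that the first branch is a loop contained in $Q_v$. The second is not such a loop, since $g\ne2$. Apply \eqref{eq:key} to $\theta_{12}$ and to the stable differential $\omega_1$. Only the first branch contributes. Since $\omega_0[p]=0$, we have $\omega_1[p]=-(c_2/c_1)\omega_2[p]$, so we obtain $\omega_2[p_1]\,\omega_2[q_1]=0$. This is false, which proves the second assertion for $m=2$.

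Suppose now that $m\ge3$. If $p\in Q_v$ lies in a branch $\{p,q\}$ that is not a loop, choose $\theta\in\Theta_v$ vanishing at $q$ but not at $p$. With $\alpha_\gamma$ from Lemma~\ref{lem:cycle}, the sum \eqref{eq:key} has exactly one nonzero term, a contradiction. So $Q_v$ is a union of loops. Let $j$ be one of them. If some branch $l$ is not contained in $Q_v$, apply \eqref{eq:key} to $\theta_{jl}$ and to a cycle through $l$. This gives $2\omega_l[p_j]\,\omega_l[q_j]=0$, again a contradiction. Hence all branches are loops contained in $Q_v$.

Take three of them, numbered $1,2,3$. For $\{i,j,l\}=\{1,2,3\}$ put
\[
F_j=\bigl(\omega_i[p_j]\,\omega_l[q_j]+\omega_i[q_j]\,\omega_l[p_j]\bigr)/c_j ,
\]
which is symmetric in $i$ and $l$. Applying \eqref{eq:key} to $\theta_{ij}$ and $\omega_l$ gives $F_i+F_j=0$. So $F_1=F_2=F_3=0$, that is, $\omega_i/\omega_l$ takes opposite values at $p_j$ and $q_j$.

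By Lemma~\ref{lem:circle} we may assume that each $p_j$ lies in the upper half plane and that $q_j=\bar p_j$. Then $\omega_i/\omega_l$ is a real rational function, so its value at $p_j$ is purely imaginary. The level curves of $|(\zeta-p_i)/(\zeta-\bar p_i)|$ are the hyperbolic circles centered at $p_i$. Hence the geodesics from $p_j$ to $p_i$ and to $p_l$ are orthogonal. The hyperbolic triangle $p_1p_2p_3$ thus has three right angles, which is impossible.
\end{proof}

Simple vertices with two branches require a second torsion differential.

\begin{lemma}\label{lem:cut}
Let $v$ be a simple vertex with two branches, all of whose neighbors are simple. Then $Q_v$ is one of the two branches, say $\{p,q\}$. The ends $p'$ and $q'$ form a branch of a single vertex $w\neq v$, which has two branches. The ends of the other branch at $w$ have residues $\pm c_p/\sqrt2$.
\end{lemma}

\begin{proof}
We first normalize an arbitrary simple vertex with two branches $\{p,q\}$ and $\{r,s\}$. Place its zeros at $0$ and $\infty$. The vanishing of $\omega_0$ at these points means that
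\[
c_p(p-q)+c_r(r-s)=0=c_p(p^{-1}-q^{-1})+c_r(r^{-1}-s^{-1}).
\]
So $pq=rs$, and we rescale to make both products equal to $1$. By Lemma~\ref{lem:zero},
\begin{equation}\label{eq:angles}
p=e^{ia},\quad r=e^{ib},\quad a,b\in\pi\bQ,\qquad c_p\sin a+c_r\sin b=0 .
\end{equation}
The involution $\iota(\zeta)=1/\zeta$ exchanges the ends in each branch, and $\iota^*\omega_0=-\omega_0$. The space $\Theta_v$ is spanned by $\theta=d\zeta/\zeta$.

Now let $p\in Q_v$ and $\nu=n_p$. By Proposition~\ref{prop:twozeros}, the branch $\{p,q\}$ leads to a component $\beta$ of $\Gamma\setminus v$. Put $\eta=\dlog\frac{\zeta-r}{\zeta-s}$ on $X_v$. As in the previous proof, $(\theta[p],\theta[q])$ is proportional to $(\eta[p],\eta[q])$. Lemma~\ref{lem:cycle} and \eqref{eq:key} show that $q\in Q_v$ and that
\begin{equation}\label{eq:R1}
\eta[p]\,\alpha_\gamma[p']+\eta[q]\,\alpha_\gamma[q']=0\qquad\text{for every cycle }\gamma\subset\beta .
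\end{equation}

Let $\vartheta$ be a torsion differential whose potential is $\nu$ on $\beta$ and $0$ elsewhere. It has residue $1$ at $p,q$ and residue $-1$ at $p',q'$. We take it to be supported on $v$ and the vertices carrying $p',q'$, with
\[
\vartheta_v=\dlog\frac{(\zeta-p)(\zeta-q)}{\zeta}.
\]
We are free to distribute its remaining residues among the zeros of the vertices carrying $p',q'$. Lemma~\ref{lem:one} applies to $\vartheta$ with $U$ the complement of $\beta$.

Suppose that $Q_v$ meets $\{r,s\}$. By the above, it contains $r$ and $s$, and they do not form a loop. Lemma~\ref{lem:cycle} gives a cycle in the component to which they lead, whose differential $\alpha$ has $\alpha[r']\ne0$. By \eqref{eq:key} and Lemma~\ref{lem:one},
\[
\theta[r]\,\alpha[r']+\theta[s]\,\alpha[s']=0=\vartheta[r]\,\alpha[r']+\vartheta[s]\,\alpha[s'] .
\]
But $\vartheta_v/\theta=(\zeta^2-1)/((\zeta-p)(\zeta-q))$ takes opposite nonzero values at $r$ and $s$, so $\alpha[r']=0$. This contradiction shows that $Q_v=\{p,q\}$. Applying Lemma~\ref{lem:one} to $\vartheta$ and a cycle through $r$ and $s$ now gives
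\begin{equation}\label{eq:R2}
\eta[p]\,\vartheta[p']+\eta[q]\,\vartheta[q']=0 .
\end{equation}

Suppose that $p'$ and $q'$ lie on different vertices $w_1$ and $w_2$. If $w_1$ had two zeros, moving the residue of $\vartheta$ from one to the other would change $\vartheta[p']$ but not $\vartheta[q']$, contradicting \eqref{eq:R2}. So $w_1$ has one zero and degree three, and the same holds for $w_2$. Take a cycle $\gamma\subset\beta$ through $w_1$. By \eqref{eq:R1} it also passes through $w_2$. Let $x_i$ and $y_i$ be the ends at $w_i$ where $\alpha_\gamma$ has residues $1$ and $-1$.

Normalize $(x_1,y_1,p')=(0,1,\infty)$. The zero on $w_1$ is then $z=c_{x_1}/c_p$, where $c_p=c_{x_1}+c_{y_1}$, and $\vartheta=d\zeta/(\zeta-z)$. At infinity,
\[
\vartheta-\frac{\omega_0}{c_p}=\Bigl(\frac{c_{x_1}-c_{y_1}}{c_p}+O(\zeta^{-1})\Bigr)\frac{d\zeta}{\zeta^2},
\qquad
\alpha_\gamma=\bigl(-1+O(\zeta^{-1})\bigr)\frac{d\zeta}{\zeta^2}.
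\]
So $\vartheta[p']/\alpha_\gamma[p']=-(c_{x_1}-c_{y_1})/c_p$. Likewise $\vartheta[q']/\alpha_\gamma[q']=-(c_{x_2}-c_{y_2})/c_q$. These ratios are equal by \eqref{eq:R1} and \eqref{eq:R2}. As $c_q=-c_p$, we get
\[
c_{x_1}-c_{y_1}+c_{x_2}-c_{y_2}=0 .
\]
The same expression in the residues of $\alpha_\gamma$ equals $4$, contradicting \eqref{eq:rational}.

Hence $p'$ and $q'$ lie on one vertex $w$, where they form a branch. By Proposition~\ref{prop:twozeros}, $w$ has two zeros and two branches. Normalize $w$ as in \eqref{eq:angles}, so that $p'=e^{ia}$, $q'=e^{-ia}$, and the other ends are $e^{\pm ib}$. Choose
\[
\vartheta_w=-\dlog\frac{(\zeta-p')(\zeta-q')}{\zeta}.
\]
This form is even under $\iota$, while $\alpha_\gamma|_{X_w}$ is odd for a cycle $\gamma\subset\beta$ through $w$. Since $\xi_{q'}\circ\iota$ is a constant multiple of $\xi_{p'}$, equations \eqref{eq:R1} and \eqref{eq:R2} force $\vartheta[p']=0$. In other words, $\vartheta_w+\omega_0/c_{p'}$ vanishes at $p'$. On $X_w$ the form $\omega_0$ is a multiple of $\zeta\,d\zeta$ divided by the monic quartic vanishing at the ends. So the condition reads
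\[
\frac2{p'}-\frac2{p'-q'}-\frac1{p'-e^{ib}}-\frac1{p'-e^{-ib}}=0 .
\]
Multiplied by $p'$, this becomes $\cot a=\sin a/(\cos a-\cos b)$, or $\cos a\cos b=\cos2a$.

The algebraic integers $A=2\cos a$ and $B=2\cos b$ therefore satisfy $B=2A-4/A$. All their conjugates lie in $(-2,2)$, so all conjugates of $A$ have absolute value greater than $1$. Thus all conjugates of $2\cos2a=A^2-2$ exceed $-1$. If $e^{2ia}$ has order $M>1$, no integer prime to $M$ lies in $[M/3,M/2]$. Testing $(M-1)/2$, $M/2-1$ and $M/2-2$ leaves only $M=4,6,10$. So $A^2$ is $2$, $3$ or $(5\pm\sqrt5)/2$. Since $4/A$ is an algebraic integer, $A^2=2$ and $B=0$. The last assertion of the lemma now follows from \eqref{eq:angles}.
\end{proof}

Call a vertex \emph{regular} if it is simple and has only one branch. A regular vertex has degree three or four, carries no loop, and does not disconnect $\Gamma$.

\begin{proposition}\label{prop:regular}
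If all vertices within distance two of $v$ are simple, then $v$ is regular.
\end{proposition}

\begin{proof}
Otherwise $v$ has two branches, by Proposition~\ref{prop:twozeros}. Let $p$ and $w$ be as in Lemma~\ref{lem:cut}, and apply that lemma again at $w$. If $Q_w=\{p',q'\}$, then the other branches at $v$ and at $w$ both have residues $\pm c_p/\sqrt2$. If $Q_w$ is the other branch at $w$, then it leads to a vertex whose remaining branch has residues $\pm c_p/2$. In both cases two circumferences have rational ratio, although some cycle contains one of the two edges and not the other. This contradicts \eqref{eq:rational}.
\end{proof}

On a regular vertex $w$, place one zero at $\infty$ and the second, if there is one, at $0$. In the second case Lemma~\ref{lem:zero} lets us assume that the four ends lie on the unit circle. In both cases,
\begin{equation}\label{eq:distinct}
|c_p|=\frac{\text{const}}{\prod_{q\ne p}|p-q|},\qquad\text{and these numbers are pairwise distinct.}
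\end{equation}
The formula follows by writing $\omega_0$ as a product, and the distinctness follows from \eqref{eq:rational}.

For a vertex $u$, let $\theta^u$ be a torsion differential whose potential is the indicator function of $u$, supported on $u$ and its neighbors. On a regular neighbor we choose it to be $\sum_p n_p^{-1}\,d\zeta/(\zeta-p)$, summed over the ends $p$ leading to $u$.

Let a cycle $\gamma$ pass through a regular vertex $w$ along the ends $q,r$. Another end $p$ at $w$ is \emph{thin} for $\gamma$ if it leads to a vertex $u\notin\gamma$ that is joined to $\gamma$ by no other edge. We then call $p$ a \emph{center} for $\{q,r\}$.

\begin{lemma}\label{lem:thin}
A regular vertex of degree three has no centers. At a regular vertex with four ends $p,q,r,s$:
\begin{enumerate}
\item[(a)] each pair of ends has at most one center;
\item[(b)] each end is a center for at most one pair;
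\item[(c)] if $p$ is a center for $\{q,r\}$, then $q$ is not a center for $\{p,s\}$.
\end{enumerate}
In particular, if a cycle passes through a regular vertex, then some end at that vertex is neither on the cycle nor thin for it.
\end{lemma}

\begin{proof}
If $p$ is a center for $\{q,r\}$, Lemma~\ref{lem:zero} applied to $\theta^u$ gives $|p-q|=|p-r|$. If every end other than $q,r$ is a center for $\{q,r\}$, then $|c_q|=|c_r|$, contradicting \eqref{eq:distinct}. This proves the first assertion and (a). Three points of a circle cannot be equidistant from a fourth point of it, which gives (b). If (c) fails, the reflection of the circle that exchanges $p$ and $q$ also exchanges $r$ and $s$. Then $|c_p|=|c_q|$, again contradicting \eqref{eq:distinct}.
\end{proof}

\begin{lemma}\label{lem:double}
Suppose that $v$ and $w$ are joined by exactly two edges, and that all vertices within distance two of $\{v,w\}$ are regular. Then $v$ and $w$ have a common neighbor.
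\end{lemma}

\begin{proof}
Suppose not. Apply the last assertion of Lemma~\ref{lem:thin} to the cycle of length two on $v,w$. It shows that $v$ is joined by two edges to another vertex $v_1$, and $w$ by two edges to another vertex $w_1\ne v_1$. The vertices $v$ and $v_1$ have no common neighbor either, so $v_1$ is joined by two edges to a vertex $v_2\notin\{v,w\}$.

Let $p,q$ be the ends at $v$ leading to $w$, and let $r,s$ be those leading to $v_1$. The situation is symmetric about $v$, so we may assume that $p\in Q_v$. Apply \eqref{eq:key} to $d\zeta/\zeta$ and to the cycle on $w,w_1$. The term indexed by $p$ is nonzero, so $q\in Q_v$ and $n_p=n_q$. Lemma~\ref{lem:zero}, applied to $\theta^w$ and the cycle on $v,v_1$, now gives $|r-p|\,|r-q|=|s-p|\,|s-q|$. Hence $|c_r|=|c_s|$, contradicting \eqref{eq:distinct}.
\end{proof}

\begin{proposition}\label{prop:graph}
Suppose that all vertices within distance $14$ of some vertex $v_0$ are simple. Then all zeros of $\omega$ are simple. Moreover, either $g\le6$, or $g=7$ and $\Gamma$ is the graph of the octahedron, or $g=9$ and $\Gamma$ is the complete bipartite graph $K_{4,4}$.
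\end{proposition}

\begin{proof}
By Proposition~\ref{prop:regular}, all vertices within distance $12$ of $v_0$ are regular, and we apply Lemmas~\ref{lem:thin} and~\ref{lem:double} only at such vertices. We write $x\sim y$ for adjacency, and name ends by the vertices they lead to.

Let $H$ be an induced subgraph in which any two edges lie on a common cycle. All the subgraphs $H$ below have this property, which is preserved by adding a vertex adjacent to two vertices of $H$. We use two observations.
\begin{enumerate}
\item[(i)] If a vertex has three ends in $H$, then any neighbor of it outside $H$ is joined to $H$ by at least two edges. This follows from Lemma~\ref{lem:thin}(b).
\item[(ii)] If at most two edges leave $H$, each from a vertex with three ends in $H$, then $\Gamma=H$. Indeed, by (i) both edges would lead to one vertex, which would either have degree two or disconnect $\Gamma$.
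\end{enumerate}

\smallskip
\noindent\emph{Case 1: there is a multiple edge $vw$ within distance $7$ of $v_0$.} We show that $\Gamma$ has at most five vertices. If the multiplicity is at least three, then $\Gamma=\{v,w\}$ by (ii). Otherwise let $u$ be a common neighbor, given by Lemma~\ref{lem:double}. If no edge leaves $\{v,w,u\}$ from $v$ or $w$, this set is all of $\Gamma$, since $u$ does not disconnect. So assume that $v\sim x$ for a fourth vertex $x$. By (i), $x\sim w$ or $x\sim u$.

Suppose that $x\sim w$. Some further end at $u$ is not thin for a triangle $vwu$. It cannot belong to a double edge leading to a fifth vertex, because $u$ and that vertex would have no common neighbor. So $u\sim x$, and $\Gamma=\{v,w,u,x\}$ by (ii).

Suppose that $x\sim u$, that $x\not\sim w$, and that $w\sim x'$ for a fifth vertex $x'$. Then $x'\sim u$ by (i). Some further end at $x$ is not thin for the triangle $vux$, and as before this forces $x\sim x'$. So $\Gamma=\{v,w,u,x,x'\}$ by (ii).

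In the remaining case, $x\sim u$ and only $u$ and $x$ can have neighbors outside $\{v,w,u,x\}$. If $u$ has none, we are done. Otherwise $u\sim y$ for a fifth vertex $y$, and $y\sim x$ by (i). If $x$ has no neighbor outside these five vertices, we are again done. Otherwise $x\sim y'$ for a sixth vertex $y'$, and $y'\sim y$ by (i). At $x$, the triangles $xvu$ and $xyy'$ then show that $y'$ is a center for $\{v,u\}$ and that $v$ is a center for $\{y,y'\}$. This contradicts Lemma~\ref{lem:thin}(c).

\smallskip
\noindent\emph{Case 2: Case 1 does not occur, and there is a triangle $abc$ within distance $3$ of $v_0$.} By Lemma~\ref{lem:thin}, each vertex of the triangle has a neighbor outside it that is adjacent to a second vertex of it. If one vertex is adjacent to all three, we obtain a complete graph $H$ on four vertices. Otherwise, after relabeling, there is a vertex $x$ adjacent to $a,b$ but not $c$, and a vertex $y$ adjacent to $a,c$ but not $b$. If $x\not\sim y$, then at $a$ the end $y$ is a center for $\{x,b\}$ and the end $x$ is a center for $\{y,c\}$, which is impossible. So we obtain a wheel $H$ with hub $a$ and rim $xbcy$.

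In both cases at most four edges leave $H$, from distinct vertices with three ends in $H$. Suppose that $H$ has two outside neighbors $u,u'$. By (i), they are attached to disjoint pairs of vertices of $H$. Join the pair attached to $u$ by an edge of $H$ or through the hub. This gives a cycle through $u$ for which all other ends at $u$ are thin, a contradiction. So $H$ has at most one outside neighbor, and $\Gamma$ has at most six vertices. If it has six vertices of degree four, it is the octahedron.

\smallskip
\noindent\emph{Case 3: neither case occurs.} Take a shortest cycle through $w=v_0$. It has no chord at $w$, so by Lemma~\ref{lem:thin} some neighbor of $w$ outside it has a second edge to it. By minimality the cycle has length four, say $waxb$, and this neighbor $c$ is adjacent to $x$. Applying Lemma~\ref{lem:thin} at $a$ to the cycles $awbx$ and $awcx$ gives neighbors $y,y'\notin\{w,x\}$ of $a$ with $y\sim b$ and $y'\sim c$. If $y\not\sim c$ and $y'\not\sim b$, then $y$ and $y'$ are both centers for $\{w,x\}$, contradicting Lemma~\ref{lem:thin}(a). So we may assume that $\{w,x,y\}$ and $\{a,b,c\}$ span a copy $H$ of $K_{3,3}$.

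An outside neighbor $u$ of $a$ is adjacent to $c$, since otherwise it is a center for both $\{w,x\}$ and $\{w,y\}$. By symmetry, an outside neighbor of any vertex of $H$ is adjacent to the whole side containing that vertex. So $H$ has at most one outside neighbor for each side, and by (ii) these vertices and $H$ make up $\Gamma$. If both neighbors $u$ and $u'$ exist, then $u\sim u'$. Otherwise the cycles $awu'x$ and $awu'y$ would make $u$ a center for two pairs at $a$. Hence $\Gamma$ is $K_{3,3}$, $K_{3,4}$ or $K_{4,4}$.

\smallskip
In every case $\Gamma$ has at most eight vertices, so all of them are simple. Finally, $2g-2$ is the number of vertices of degree three plus twice the number of vertices of degree four, which gives the stated genera.
\end{proof}

The two remaining graphs are excluded by a degree computation on the whole Teichm\"uller curve. The intersection numbers below are those of \cite{CM12}, and the bound on the degree of the Hodge bundle is due to Yu and Zuo \cite{YZ}.

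\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $g\ge7$ and that all zeros are simple. By Proposition~\ref{prop:graph}, either $g=7$ and every cusp has the octahedron as its dual graph, or $g=9$ and every cusp has dual graph $K_{4,4}$.

After a finite base change we have a stable family $\pi\colon S\to B$ over a compact curve, in which the zeros $z_i$ are disjoint sections. Let $L$ be the line bundle spanned by $\omega$, and let $\ell=\deg L>0$. Then
\[
\omega_{S/B}=\pi^*L\otimes\mathcal O\Bigl(\sum_iz_i\Bigr).
\]
Adjunction gives $-z_i^2=\omega_{S/B}\cdot z_i=\ell/2$, and hence $\omega_{S/B}^2=3(g-1)\ell$. A holomorphic form vanishing at all the $z_i$ is a multiple of $\omega$. So evaluation at a suitable set of $g-1$ zeros is generically injective on $\pi_*\omega_{S/B}/L$, and
\[
\deg\pi_*\omega_{S/B}\le\ell+(g-1)\ell/2 .
\]
Let $\delta$ be the sum of the integers $n_e$ over all nodes $xy=t^{n_e}$ of all singular fibers. Noether's formula $12\deg\pi_*\omega_{S/B}=\omega_{S/B}^2+\delta$ gives
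\begin{equation}\label{eq:delta}
\delta\le(3g+9)\ell .
\end{equation}

For $i\ne j$, take a function on $S$ whose divisor is $N(z_i-z_j)$ plus a vertical divisor. Regard the dual graph of a cusp as an electrical network with resistances $n_e$. By the discussion of \eqref{eq:node}, the orders of the function along the components form the potential of a current of strength $N$ from the vertex of $z_i$ to the vertex of $z_j$. Intersecting the divisor with $z_i-z_j$ therefore gives
\begin{equation}\label{eq:resistance}
\sum_{\text{cusps}}R_{ij}=-z_i^2-z_j^2=\ell ,
\end{equation}
where $R_{ij}$ is the effective resistance between these two vertices.

We have $R_{ij}\le\sum_en_eI_e^2$ for every unit flow $I$ between the two vertices. Take the electrical flow for unit resistances, and average over all pairs $i\ne j$. Both graphs are edge transitive, and each vertex carries two zeros. So the average of $R_{ij}$ is at most $\rho\,|E|^{-1}\sum_en_e$, where $|E|$ is the number of edges and $\rho$ is the average for unit resistances. With \eqref{eq:resistance}, this gives $\delta\ge|E|\ell/\rho$.

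For unit resistances, adjacent vertices have resistance $5/12$ in the octahedron and $7/16$ in $K_{4,4}$. In both graphs, distinct nonadjacent vertices have resistance $1/2$. For the octahedron,
\[
\rho=\tfrac1{11}\bigl(8\cdot\tfrac5{12}+2\cdot\tfrac12\bigr)=\tfrac{13}{33},\qquad\text{so}\qquad\delta\ge\tfrac{396}{13}\ell>30\ell .
\]
For $K_{4,4}$,
\[
\rho=\tfrac1{15}\bigl(8\cdot\tfrac7{16}+6\cdot\tfrac12\bigr)=\tfrac{13}{30},\qquad\text{so}\qquad\delta\ge\tfrac{480}{13}\ell>36\ell .
\]
Both inequalities contradict \eqref{eq:delta}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Only the genera $2\le g\le6$ can occur. Genus two contributes one curve \cite{McM06}. Each genus contains only finitely many Teichm\"uller curves whose trace field has degree at least three \cite{EFW18}.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}
We keep the notation of the previous section. By Proposition~\ref{prop:graph}, if there is a multiple zero then every vertex of $\Gamma$ is close to one. It remains to bound the degrees of the vertices that are not simple.

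We use the following theorem of Beukers and Smyth \cite{BS02}. Let a Laurent polynomial in $x,y$ have a Newton polygon of area $V>0$, and suppose that it has no factor $x^iy^j-\varepsilon$ with $\varepsilon$ a root of unity. Then it vanishes on at most $22V$ pairs of roots of unity.

\begin{lemma}\label{lem:22}
Every vertex of $\Gamma$ carries at most $22$ zeros.
\end{lemma}

\begin{proof}
Suppose that $v$ carries at least three zeros, and let $z_1$ be one of them. Then $v$ has degree at least five, so by Lemma~\ref{lem:circle} it has two distinct branches $\{p,q\}$ and $\{r,s\}$. Let $x$ and $y$ be the functions on $X_v$ with divisors $p-q$ and $r-s$ that equal $1$ at $z_1$. By Lemma~\ref{lem:zero}, both take a root of unity as value at every zero. The map $(x,y)$ is injective, and its image satisfies an irreducible equation of bidegree $(1,1)$. All four coefficients of this equation are nonzero, because $p,q,r,s$ are distinct. So the theorem of Beukers and Smyth applies with $V=1$.
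\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $\kappa=\sum_i(k_i-1)$. By Theorem~\ref{thm:main}, we may assume that $\kappa\ge1$ and $g\ge3$. For a vertex $v$ that is not simple, let $\kappa_v\ge1$ be the part of this sum coming from the zeros on $v$. By Lemma~\ref{lem:22}, the orders of these zeros add up to at most $\kappa_v+22\le23\kappa_v$, and $v$ has degree at most $25\kappa_v$.

By Proposition~\ref{prop:twozeros}, each simple vertex has at most two zeros and degree at most four. By Proposition~\ref{prop:graph}, it lies within distance $14$ of a vertex that is not simple. The number of simple vertices is therefore at most
\[
25\kappa\,(1+3+\cdots+3^{13})<6\cdot10^7\kappa .
\]
Hence $2g-2\le23\kappa+12\cdot10^7\kappa$, and so $g\le10^8\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:codim}]
Theorem~\ref{thm:general} bounds the genus, and \cite{EFW18} gives finiteness in each genus $g\ge3$.
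\end{proof}

\begin{remark}
The decagon shows that some lower bound on the genus is needed in Theorem~\ref{thm:main}. The linear growth in Theorem~\ref{thm:general} has the right order. Indeed, when $2g+1$ is prime, the double regular $(2g+1)$-gon generates an algebraically primitive curve in $\cH(2g-2)$ \cite{Vee89}, and there $\sum_i(k_i-1)=2g-3$.

Simplicity of the zeros is essential to the method. On a hyperelliptic surface in $\cH(2^{g-1})$ whose zeros are Weierstrass points, all differences of zeros are automatically torsion. A bound on the genus in terms of the largest order of a zero would therefore have to use more than the torsion condition.
\end{remark}

\end{document}
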